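\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\UClim}{\operatorname*{UC\!-\!lim}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\bp}{\mathbf p}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

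\title[Polynomial recurrence in totally ergodic systems]
{Polynomial multiple recurrence in totally ergodic systems and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that integer-valued polynomials $p_1,\ldots,p_d$ are good for
multiple recurrence in all totally ergodic systems if and only if the
equation $\sum_i\bigl(Q_i(x+p_i(\bt))-Q_i(x)\bigr)=1$ has no solution in
polynomials $Q_i$. This answers a question of Bergelson, Leibman, and
Lesigne. The condition can be decided by solving a finite linear system.
It also characterizes multiple recurrence in totally minimal systems and,
for polynomials in one variable, the validity of the polynomial
Szemer\'edi theorem in all large prime fields. We further show that the
limit of a polynomial average in a totally ergodic system depends on the
polynomials only through their algebraic relations, and that the minimal
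proportion of polynomial progressions in a subset of $\F_q$ of given
density converges as the prime $q$ grows.
\end{abstract}

\maketitle

\section{Introduction}

In the dynamical form given to it by Furstenberg \cite{Fu}, Szemer\'edi's
theorem says that a set of positive measure returns to itself along
arithmetic progressions of every length. Bergelson and Leibman \cite{BL}
replaced the progression by the values of polynomials vanishing at the
origin. Once constant terms are allowed, recurrence can fail for a
rotation on finitely many points; for example, $n^2+1$ is never divisible
by $3$. Bergelson, Leibman, and Lesigne \cite{BLL} proved that, in the
class of all systems, it suffices to test these rotations. A family is
good for multiple recurrence exactly when it is \emph{jointly
intersective}, that is, has a common zero modulo every positive integer.

A totally ergodic system has no nontrivial finite factor, and in such a
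system every nonconstant polynomial is good for single recurrence. In
\cite[Section~6.2]{BLL}, the same authors asked for a necessary and
sufficient condition for \emph{multiple} recurrence in totally ergodic
systems, and noted that the complexity of the family has to play a role.
Obstructions of every degree do occur. The pair $(2n+1,3n+1)$ fails for
an irrational rotation, the triple $(n,2n,n^2+1)$ fails for a skew product
on $\T^2$, and Appendix~\ref{sec:model} continues this sequence.

Several classes of good families are known besides the jointly
intersective ones. Frantzikinakis and Kra \cite{FK} treated the case in
which $1,p_1,\ldots,p_d$ are linearly independent. Frantzikinakis
\cite{Fr} treated multiples of a single polynomial and computed the limits
for families of three polynomials. Further limit formulas, under
assumptions on the system or on the family, were obtained by Leibman
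\cite{L10} and Kuca \cite{Ku}. For totally minimal systems, Qiu \cite{Qiu}
settled the case of one polynomial, and Glasscock, Koutsogiannis, Le,
Moreira, Richter, and Robertson \cite[Theorem~D]{G+} that of the families
$(p,2p,\ldots,dp)$.

The closest earlier work is that of Ouyang, Qiu, and Ye \cite{OQY}. They
proved that polynomial orbit closures of the diagonal in a connected
minimal nilsystem are connected. From this they deduced recurrence along
$p_1(kn+j),\ldots,p_d(kn+j)$ when $p_i(0)=0$ and $T^k$ is ergodic or
minimal. These families have the common rational zero $-j/k$. We use their
interpolation method to treat arbitrary families, which need not have a
common zero in any field.

\subsection{Recurrence statements and the algebraic condition}

Let $m,d\in\N$, let $\bt=(t_1,\ldots,t_m)$, and let
$\bp=(p_1,\ldots,p_d)\in\Q[\bt]^d$ satisfy $p_i(\Z^m)\subseteq\Z$.
Throughout, $p_0:=0$ and all systems are invertible. We compare three
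properties of $\bp$.

\begin{description}[style=multiline,leftmargin=1.8cm,itemsep=0.6em]
\item[(Meas)]
Whenever $(X,\mu,T)$ is totally ergodic and $\mu(E)>0$, some $\bn\in\Z^m$
satisfies
\[
\mu\bigl(E\cap T^{-p_1(\bn)}E\cap\cdots\cap T^{-p_d(\bn)}E\bigr)>0.
\]
\item[(Top)]
Whenever $(X,T)$ is totally minimal and $U\subseteq X$ is open and
nonempty, some $\bn\in\Z^m$ satisfies
\[
U\cap T^{-p_1(\bn)}U\cap\cdots\cap T^{-p_d(\bn)}U\neq\emptyset.
\]
\item[(Alg)]
There are no $Q_1,\ldots,Q_d\in\Q[u]$ such that, in $\Q[x,\bt]$,
\begin{equation}\label{eq:obstruction}
\sum_{i=1}^d\bigl(Q_i(x+p_i(\bt))-Q_i(x)\bigr)=1.
\end{equation}
\end{description}

\noindent\textbf{Convention.}
By a \emph{family} we mean a tuple $\bp$ as above in which $p_i-p_j$ is
nonconstant for $0\leq i<j\leq d$.

This excludes only trivial cases. Deleting a zero or repeated polynomial
affects none of the three properties. If some $p_i-p_j$ is a nonzero
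constant, then \eqref{eq:obstruction} has a linear solution, and
Section~\ref{sec:necessity} shows that all three fail.

For bounded functions on a measure-preserving system, we write
\[
L_{\bp}(f_0,\ldots,f_d):=\UClim_{\bn\in\Z^m}
\int_X\prod_{i=0}^df_i(T^{p_i(\bn)}y)\,d\mu(y),
\qquad L_{\bp}(f):=L_{\bp}(f,\ldots,f).
\]
Here $\UClim$ is the common limit of the averages along all F{\o}lner
sequences. It exists by \cite{HKp,L05a}.

\subsection{Main results}

\begin{maintheorem}\label{thm:main}
For every family $\bp$, the properties \textup{(Meas)}, \textup{(Top)},
and \textup{(Alg)} are equivalent. When they hold, for each $\delta>0$
there is $c=c(\bp,\delta)>0$ such that
\[
L_{\bp}(\mathbf 1_E)\geq c
\]
for every totally ergodic system and every set $E$ with
$\mu(E)\geq\delta$.
\end{maintheorem}

By Lemma~\ref{lem:degree}, any solution of \eqref{eq:obstruction} has
$\deg Q_i<\binom{d+1}2$. Thus (Alg) says that an explicit finite system of
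linear equations is inconsistent. It holds, for instance, if the $p_i$
have a common zero in $\mathbb C^m$, such as when they are all divisible
by $n^2+1$. A common zero is not necessary: if $r(0)\neq0$, then
$(n,2n,\ldots,kn,r(n))$ satisfies (Alg) exactly when $\deg r>k$.

The theorem extends to ergodic systems with any rational spectrum.

\begin{corollary}\label{cor:local}
Suppose that $\bp$ satisfies \textup{(Alg)}, and let $(X,\mu,T)$ be
ergodic. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $L_{\bp}(\mathbf 1_E)>0$ whenever $\mu(E)>0$;
\item if $k\in\N$ and $e^{2\pi i/k}$ is an eigenvalue of $T$, then
$p_1,\ldots,p_d$ have a common zero modulo $k$.
\end{enumerate}
\end{corollary}

Jointly intersective families satisfy (Alg), as one sees by clearing
denominators in \eqref{eq:obstruction} and reducing modulo a large
integer. The corollary therefore contains the recurrence theorem of
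\cite{BLL} for ergodic systems. It also contains measurable recurrence in
residue classes \cite{OQY}, because the orders of the rational eigenvalues
are prime to $k$ when $T^k$ is ergodic.

An \emph{algebraic relation} of $\bp$, in the terminology of \cite{Ku}, is
an element of the vector space
\[
\cR(\bp):=\Bigl\{(Q_0,\ldots,Q_d)\in\R[u]^{d+1}:
\sum_{i=0}^dQ_i(x+p_i(\bt))=0\Bigr\}.
\]
The next result shows that this space determines the limit itself.

\begin{maintheorem}\label{thm:comparison}
Let $\bp$ and $\bp'$ be families of the same length, possibly in different
numbers of variables. Then $L_{\bp}=L_{\bp'}$, as multilinear forms on
every totally ergodic system, if and only if $\cR(\bp)=\cR(\bp')$.
\end{maintheorem}

Special cases of the ``if'' direction were known for multiples of one
polynomial \cite{Fr}, for families with only linear relations \cite{Ku},
and for reparameterizations of a given family \cite{OQY}.

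\subsection{Polynomial progressions in prime fields}

Let $m=1$, and let $q$ be a prime dividing no denominator of a coefficient
of $\bp$. For functions on $\F_q$, put
\[
L_{\bp,q}(f_0,\ldots,f_d):=\frac1{q^2}\sum_{x,t\in\F_q}
\prod_{i=0}^df_i(x+p_i(t)),
\qquad L_{\bp,q}(f):=L_{\bp,q}(f,\ldots,f).
\]
For $0<\delta\leq1$, let $\sigma_q(\delta)$ be the minimum of
$L_{\bp,q}(\mathbf 1_E)$ over $E\subseteq\F_q$ with $|E|\geq\delta q$. Let
$\sigma(\delta)$ be the infimum of $L_{\bp}(\mathbf 1_E)$ over all totally
ergodic systems and all $E$ with $\mu(E)\geq\delta$.

\begin{maintheorem}\label{thm:finite}
Let $\bp$ be a family in one variable, and let $q\to\infty$ through the
primes.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $0<\delta\leq1$, one has
$\sigma_q(\delta)\to\sigma(\delta)$.
\item If \textup{(Alg)} holds and $q$ is large in terms of $\bp$ and
$\delta$, then every subset of $\F_q$ of density at least $\delta$
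contains $x,x+p_1(t),\ldots,x+p_d(t)$ for $\gg_{\bp,\delta}q^2$ pairs
$(x,t)$. If \textup{(Alg)} fails and $q$ is large, then $\F_q$ is a union
of $(4d)^d$ sets, none of which contains such a progression.
\item If $\bp'$ is a family in one variable with $\cR(\bp')=\cR(\bp)$,
then $L_{\bp,q}-L_{\bp',q}\to0$ uniformly on tuples of $[0,1]$-valued
functions.
\end{enumerate}
\end{maintheorem}

The positive assertion in (ii) follows from \cite{BL} for families
vanishing at the origin. For independent families it is known with a power
saving, by work of Bourgain and Chang \cite{BC} and of Peluse \cite{Pe};
our argument gives no rate. For systems of linear forms, the convergence
in (i) is due to Croot \cite{Cr} in the case of three-term progressions
and to Candela and Sisask \cite{CS} in general.

\subsection{Proof strategy and organization}

As in \cite{BLL}, the task is to show that, in a nilsystem, the polynomial
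orbit closure of the diagonal contains the diagonal. We start from the
idea of \cite{OQY}. A connected nilsystem is written as a unipotent affine
system, and an orbit is interpolated by a real polynomial curve $\beta$.
The logarithmic derivative of $\beta$ turns any rational obstruction to
equidistribution into an invariant horizontal character, which minimality
excludes. We apply this argument inside a group $H_{\bp}$ that is defined
in advance and does not depend on the translation part of the affine map.
The orbit closure turns out to be the image of a single coset of
$H_{\bp}$.

In logarithmic coordinates, the condition that
$(\beta(w_0),\ldots,\beta(w_d))$ lie in this coset consists of equations
of the separated form $\sum_iQ_i(w_i)=0$. They hold at $w_i=x+p_i(\bt)$,
so they are algebraic relations of $\bp$. Condition (Alg) says precisely
that all algebraic relations also hold on the diagonal.

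Because $H_{\bp}$ does not depend on the translation, we may perturb a
periodic orbit to a minimal one and conversely. This gives
Theorem~\ref{thm:finite}.

Section~\ref{sec:prelim} lists the results that we quote.
Sections~\ref{sec:affine}--\ref{sec:relations} carry out the argument on
nilmanifolds. Theorems~\ref{thm:main} and~\ref{thm:comparison} are proved
in Section~\ref{sec:recurrence}, and Theorem~\ref{thm:finite} in
Section~\ref{sec:finite}. Appendix~\ref{sec:model} works out the criterion
for a model family.

\section{Preliminaries}\label{sec:prelim}

\subsection{Nilsystems and characteristic factors}

A system is \emph{totally ergodic} or \emph{totally minimal} if every
$T^k$, $k\in\N$, is ergodic or minimal, respectively. A \emph{nilsystem}
is a translation on a compact nilmanifold $X$, with Haar measure $m_X$.
For nilsystems, the existence of a dense orbit, minimality, ergodicity,
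and unique ergodicity are equivalent. For minimal nilsystems,
connectedness, total minimality, and total ergodicity are equivalent. If a
minimal nilsystem has $\kappa$ components, then $T$ permutes them
cyclically and $T^\kappa$ is totally ergodic on each. See \cite{Pa,HKb}.

\begin{theorem}[\cite{HK,HKp,L05a}]\label{thm:char}
Let $\bp$ be a family and let $s$ be sufficiently large in terms of $\bp$.
In every ergodic system, $L_{\bp}(f_0,\ldots,f_d)$ is unchanged when the
$f_i$ are replaced by their conditional expectations on the Host--Kra
factor $\mathcal Z_s$. This factor is an inverse limit of ergodic
nilsystems of step at most $s$.
\end{theorem}

For functions bounded by $1$, telescoping gives
\begin{equation}\label{eq:stability}
|L_{\bp}(f_0,\ldots,f_d)-L_{\bp}(f_0',\ldots,f_d')|
\leq\sum_{i=0}^d\|f_i-f_i'\|_1,
\end{equation}
and the same bound holds for $L_{\bp,q}$.

We use Qiu's theorem \cite[Theorem~B]{Qiu} in the form given in
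\cite[Theorem~1.1]{G+}.

\begin{theorem}\label{thm:qiu}
Let $\pi:X\to X_\infty$ be the maximal infinite-step pro-nilfactor of a
minimal system $(X,T)$, let $U\subseteq X$ be open and nonempty, and let
$W$ be the interior of $\pi(U)$. Let $\bp\in\Z[t]^d$ be a family. If
$\bigcap_{i=0}^dT^{-p_i(n)}W\neq\emptyset$ for some $n\in\Z$, then
$\bigcap_{i=0}^dT^{-p_i(n')}U\neq\emptyset$ for some $n'\in\Z$.
\end{theorem}

The set $W$ is nonempty, since factor maps of minimal systems are
semiopen. We also need a special case of Leibman's nilpotent recurrence
theorem.

\begin{theorem}[\cite{L98}]\label{thm:nilrec}
If invertible measure-preserving transformations $T_0,\ldots,T_d$ of a
probability space generate a nilpotent group and $\mu(E)>0$, then
$\mu\bigl(\bigcap_iT_i^{-n}E\bigr)>0$ for some $n\in\N$.
\end{theorem}

\subsection{Polynomial mappings and equidistribution}

Let $H$ be a connected, simply connected nilpotent Lie group with Lie
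algebra $\fh$ and lattice $\Theta$. Rationality refers to the $\Q$-span of
$\log\Theta$. A connected subgroup has rational Lie algebra exactly when
it meets $\Theta$ in a lattice \cite[Chapter~5]{CG}. A functional
$\ell\in\fh^*$ is \emph{horizontal} if it vanishes on $[\fh,\fh]$. In that
case $y\mapsto\ell(\log y)$ is a homomorphism $H\to\R$, which we also
denote by $\ell$.

A map $h:\R^r\to H$ is \emph{polynomial of degree at most $D$} if
$\log h$ is an ordinary polynomial map of degree at most $D$. By
\cite[Theorem~A]{L05b}, there is then a probability measure $\nu(h)$ on
$H/\Theta$ with
\[
\int\varphi\,d\nu(h)=\UClim_{\bz\in\Z^r}\varphi(h(\bz)\Theta)
\qquad(\varphi\in C(H/\Theta)).
\]

\begin{theorem}[Green and Tao]\label{thm:GT}
Let $h_k:\R^r\to H$ be polynomial of degree at most $D$, with
$h_k(\mathbf 0)=e$. If $\nu(h_k)$ does not converge weakly to Haar
measure, then there is a nonzero rational horizontal functional $\ell$
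such that $\ell(h_k(\Z^r))\subseteq\Z$ for infinitely many $k$.
\end{theorem}

This is a limiting form of \cite[Theorem~8.6]{GT}, for boxes with equal
sides. Indeed, all $h_k$ are adapted to the filtration
$(H_{\lceil j/D\rceil})_{j\geq1}$ formed from the lower central series.
For some fixed $\varepsilon>0$ and infinitely many $k$, the orbit on
$\{1,\ldots,M\}^r$ fails to be $\varepsilon$-equidistributed for all large
$M$. The cited theorem provides $\ell$, in a finite set independent of $k$
and $M$, such that the nonconstant coefficients of $\ell\circ h_k$ in the
binomial basis are within $O(1/M)$ of integers. One lets $M\to\infty$ and
applies the pigeonhole principle, first in $M$ and then in $k$.

\section{Affine models and interpolation}\label{sec:affine}

The constructions in this section are taken from \cite[Section~3]{OQY}.

An \emph{affine datum} is a triple $(N,\Lambda,A)$, where $N$ is a
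connected, simply connected nilpotent Lie group, $\Lambda$ is a lattice in
$N$, and $A$ is an automorphism with $A(\Lambda)=\Lambda$ whose
differential $A_*$ on $\fn:=\operatorname{Lie}(N)$ is unipotent. For
$b\in N$, put
\[
F_b(y\Lambda):=bA(y)\Lambda.
\]
By \cite[Lemma~3.1]{OQY}, every connected minimal nilsystem on $G/\Gamma$
is conjugate to some $(N/\Lambda,F_b)$. The group $N$ constructed there is
the universal cover of the identity component of $G$, so its step is at
most that of $G$.

The map $\cD:=\log A_*$ is a rational nilpotent derivation of $\fn$. Write
$A_*^u:=\exp(u\cD)$ for $u\in\R$. Let $\widehat N=N\rtimes\R$ be the simply
connected group with Lie algebra $\fn\oplus\R S$, where $[S,Y]=\cD Y$. It
is nilpotent \cite[Lemma~3.2]{OQY}, and conjugation by $\tau:=\exp S$
induces $A$ on $N$. In particular, $F_b$ is a nilsystem, namely
translation by $b\tau$ on $(N\rtimes\Z)/(\Lambda\rtimes\Z)$. Define
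\[
v_b:=\log(b\tau)-S\in\fn,
\qquad
\beta_b(u):=\exp\bigl(u(S+v_b)\bigr)\exp(-uS)\in N.
\]
The map $b\mapsto v_b$ is a homeomorphism of $N$ onto $\fn$, and
$\log\beta_b(u)$ is a polynomial in $(u,v_b)$.

Let $\Xi$ be the countable set of nonzero rational horizontal functionals
$\eta\in\fn^*$ with $\eta\circ\cD=0$.

\begin{lemma}\label{lem:interpolation}
For $b\in N$, $n\in\Z$, $u\in\R$, and $\eta\in\Xi$,
\[
F_b^n(\Lambda)=\beta_b(n)\Lambda,\qquad
\beta_b(u)^{-1}\beta_b'(u)=A_*^uv_b,\qquad
\eta(\beta_b(u))=u\,\eta(v_b)=u\,\eta(b).
\]
\end{lemma}

\begin{proof}
We have $\beta_b(0)=e$ and
$\beta_b(u+1)=b\tau\beta_b(u)\tau^{-1}=bA(\beta_b(u))$, which gives the
first formula. By the product rule, the left logarithmic derivative is
$\operatorname{Ad}(\exp uS)(S+v_b)-S=A_*^uv_b$. Hence $\eta\circ\beta_b$
has constant derivative $\eta(v_b)$, and $\beta_b(1)=b$.
\end{proof}

\section{Equidistribution for generic translations}\label{sec:equi}

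Fix an affine datum. Call $b\in N$ \emph{irrational} if $\eta(b)\notin\Z$
for all $\eta\in\Xi$. Call a sequence $(b_k)$ \emph{generic} if, for each
$\eta\in\Xi$, one has $\eta(b_k)\notin\Z$ for all large $k$. The
irrational elements are dense, since their logarithms form the complement
of countably many affine hyperplanes. Every sequence converging to an
irrational element is generic.

In this section we allow $d=0$. Write $\bz=(x,\bt)\in\R^{1+m}$,
$\partial_0:=\partial/\partial x$, and $\partial_j:=\partial/\partial t_j$
for $1\leq j\leq m$. Put $u_i(\bz):=x+p_i(\bt)$, and define
$\Psi_{j,\bz}:\fn\to\fn^{d+1}$ by
\[
\Psi_{j,\bz}(Y):=
\bigl(\partial_ju_i(\bz)\,A_*^{u_i(\bz)}Y\bigr)_{i=0}^d
\qquad(0\leq j\leq m).
\]
Since $\partial_0u_i=1$ and $\partial_ju_i$ does not depend on $x$,
\begin{equation}\label{eq:Psi}
\Psi_{j,\bz}([Y,Y'])=[\Psi_{j,\bz}(Y),\Psi_{0,\bz}(Y')],
\qquad
\partial_0\Psi_{j,\bz}=\Psi_{j,\bz}\circ\cD.
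\end{equation}

Let $\fh_{\bp}$ be the Lie algebra generated by the images of all the
$\Psi_{j,\bz}$, and put $H_{\bp}:=\exp\fh_{\bp}$. In a rational basis,
$\Psi_{j,\bz}$ is a polynomial in $\bz$ with rational coefficients, so
$\fh_{\bp}$ is rational. For $\bw\in\R^{d+1}$, set
\[
\boldsymbol\beta_b(\bw):=(\beta_b(w_0),\ldots,\beta_b(w_d)),
\qquad
g_b(\bz):=\boldsymbol\beta_b(u_0(\bz),\ldots,u_d(\bz)).
\]
Lemma~\ref{lem:interpolation} gives
\begin{equation}\label{eq:logder}
g_b(\bz)^{-1}\partial_jg_b(\bz)=\Psi_{j,\bz}(v_b)\in\fh_{\bp}.
\end{equation}
Integrating along rays from the origin, we obtain
\begin{equation}\label{eq:coset}
h_b(\bz):=g_b(\mathbf 0)^{-1}g_b(\bz)\in H_{\bp}
\qquad(\bz\in\R^{1+m}).
\end{equation}
Let $\lambda_{\bp,b}$ be the translate by $g_b(\mathbf 0)$ of the Haar
measure of the subnilmanifold $H_{\bp}\Lambda^{d+1}/\Lambda^{d+1}$. It
depends only on the coset $g_b(\mathbf 0)H_{\bp}$, and it is weakly
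continuous in $b$.

The next proof adapts the character elimination of
\cite[Section~5]{OQY}.

\begin{proposition}\label{prop:equi}
If $(b_k)$ is generic and $b_k\to b$, then
$\nu(g_{b_k})\to\lambda_{\bp,b}$.
\end{proposition}

\begin{proof}
Since $g_{b_k}(\mathbf 0)\to g_b(\mathbf 0)$, it suffices to show that
$\nu(h_{b_k})$ tends to Haar measure on
$H_{\bp}/(H_{\bp}\cap\Lambda^{d+1})$. Suppose that it does not. The maps
$h_{b_k}$ have degree at most some $D$ independent of $k$. By
Theorem~\ref{thm:GT}, there is a nonzero rational horizontal
$\ell\in\fh_{\bp}^*$ such that $P_k:=\ell\circ h_{b_k}$ is integer-valued
on $\Z^{1+m}$ for infinitely many $k$. For these $k$, the polynomial
$D!\,P_k$ has integer coefficients.

A nonzero horizontal functional cannot vanish on a generating set. Thus
$\eta_0:=\ell\circ\Psi_{j,\bz}\neq0$ for some $j$ and $\bz$. As this
expression is polynomial in $\bz$, we may take $\bz\in\Z^{1+m}$. Then
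$\eta_0$ is rational, and it is horizontal by \eqref{eq:Psi}. Choose
$r\geq0$ maximal with $\eta_0\circ\cD^r\neq0$. The derivation $\cD$
preserves $[\fn,\fn]$, so
\[
\eta:=D!\,\eta_0\circ\cD^r\in\Xi.
\]
By Lemma~\ref{lem:interpolation}, \eqref{eq:Psi}, and \eqref{eq:logder},
\[
\eta(b_k)=\eta(v_{b_k})
=D!\,\ell\bigl(\Psi_{j,\bz}(\cD^rv_{b_k})\bigr)
=D!\,\partial_0^r\partial_jP_k(\bz).
\]
This is an integer for infinitely many $k$, contrary to genericity.
\end{proof}

\begin{corollary}\label{cor:limit}
The map $F_b$ is minimal if and only if $b$ is irrational. In that case
$F_b$ is totally ergodic and, for $f_0,\ldots,f_d\in C(N/\Lambda)$,
\begin{equation}\label{eq:limit}
L_{\bp}(f_0,\ldots,f_d)
=\UClim_{(x,\bn)\in\Z^{1+m}}\prod_{i=0}^df_i(F_b^{x+p_i(\bn)}\Lambda)
=\int f_0\otimes\cdots\otimes f_d\,d\lambda_{\bp,b}.
\end{equation}
\end{corollary}

\begin{proof}
The first assertion is Parry's criterion \cite{Pa}, which we can also read
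off as follows. If $\eta(b)\in\Z$, pass to an integer multiple of $\eta$
with $\eta(\Lambda)\subseteq\Z$. Then $y\Lambda\mapsto\eta(y)+\Z$ is
continuous, nonconstant, and $F_b$-invariant. If $b$ is irrational, apply
Proposition~\ref{prop:equi} to the constant sequence $b$. For $d=0$ one
has $H_{\bp}=N$, so the orbit of $\Lambda$ is dense. Hence the connected
nilsystem $F_b$ is minimal and totally ergodic.

For general $d$, the proposition gives the second equality in
\eqref{eq:limit}. Let $(\Phi_k)$ be a F{\o}lner sequence in $\Z^m$. By
unique ergodicity, there is $M_k\geq k$ such that, for all $\bn\in\Phi_k$,
the average of $\prod_if_i(F_b^{x+p_i(\bn)}\Lambda)$ over
$1\leq x\leq M_k$ is within $1/k$ of
$\int\prod_if_i\circ F_b^{p_i(\bn)}\,dm_{N/\Lambda}$. The sets
$\{1,\ldots,M_k\}\times\Phi_k$ form a F{\o}lner sequence, and the first
equality follows.
\end{proof}

\section{Algebraic relations and the diagonal}\label{sec:relations}

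\subsection{The space of relations}

A solution of \eqref{eq:obstruction} becomes a relation after adjoining
$Q_0:=-1-\sum_{i\geq1}Q_i$. A Wronskian argument of a classical kind
therefore bounds its degree.

\begin{lemma}\label{lem:degree}
If $(Q_0,\ldots,Q_d)\in\cR(\bp)$, then $\deg Q_i<\binom{d+1}2$ for all
$i$.
\end{lemma}

\begin{proof}
Restricting $\bt$ to a line on which all $p_i-p_j$ remain nonconstant, we
may assume that $m=1$. Take a nonzero relation, put $s:=\max_i\deg Q_i$,
and write $Q_i(x)=c_i(\partial_x)x^s$ with $c_i\in\R[\zeta]$. Then some
$c_i(0)$ is nonzero. By Taylor's formula, the relation says that
$\sum_ic_i(\partial_x)e^{p_i(t)\partial_x}$ annihilates $x^s$.
Equivalently,
\[
\sum_{i=0}^dc_i(\zeta)e^{\zeta p_i(t)}\equiv0\pmod{\zeta^{s+1}}
\qquad\text{in }\R[t][[\zeta]].
\]
Write $\partial_t^je^{\zeta p_i}=a_{ji}e^{\zeta p_i}$. The polynomial
$a_{ji}\in\R[t,\zeta]$ has degree at most $j$ in $\zeta$, and its
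coefficient of $\zeta^j$ is $(p_i')^j$. Hence
$W:=\det(a_{ji})_{0\leq j,i\leq d}$ has degree exactly $\binom{d+1}2$ in
$\zeta$, with leading coefficient $\prod_{i<j}(p_j'-p_i')\neq0$.

Differentiate the congruence $0,1,\ldots,d$ times and multiply by the
adjugate matrix. This gives
$Wc_ie^{\zeta p_i}\equiv0\pmod{\zeta^{s+1}}$ for all $i$. One of the
$c_ie^{\zeta p_i}$ is a unit, so $\zeta^{s+1}$ divides $W$.
\end{proof}

Define
\[
V_{\bp}:=\Bigl\{\bw\in\R^{d+1}:\sum_{i=0}^dQ_i(w_i)=0
\text{ for all }(Q_0,\ldots,Q_d)\in\cR(\bp)\Bigr\}.
\]

\begin{lemma}\label{lem:diagonal}
If \textup{(Alg)} holds, then $(w,\ldots,w)\in V_{\bp}$ for all $w\in\R$.
\end{lemma}

\begin{proof}
Suppose that some relation has $\sum_{i=0}^dQ_i\neq0$. Differentiation in
$x$ shows that $\cR(\bp)$ is stable under $(Q_i)\mapsto(Q_i')$. After
differentiating and scaling, we may therefore assume that
$\sum_{i=0}^dQ_i=-1$. Then $Q_1,\ldots,Q_d$ solve \eqref{eq:obstruction}
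over $\R$. Since this is a linear system with rational coefficients, it
also has a solution over $\Q$.
\end{proof}

\subsection{Equations for the orbit closure}

\begin{proposition}\label{prop:hull}
Let $(N,\Lambda,A)$ be an affine datum and let $b\in N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $\boldsymbol\beta_b(V_{\bp})\subseteq g_b(\mathbf 0)H_{\bp}$.
\item If $\cR(\bp)=\cR(\bp')$, then $\lambda_{\bp,b}=\lambda_{\bp',b}$.
\item If \textup{(Alg)} holds and $b$ is irrational, then
$\lambda_{\bp,b}$ is the Haar measure of
$H_{\bp}\Lambda^{d+1}/\Lambda^{d+1}$, and this subnilmanifold contains the
diagonal.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $\ell=(\ell_0,\ldots,\ell_d)$ be any linear functional on
$\fn^{d+1}$ that vanishes on $\fh_{\bp}$. Define real polynomials
\[
Q_i(u):=\ell_i\Bigl(\log\bigl(\beta_b(p_i(\mathbf 0))^{-1}\beta_b(u)\bigr)\Bigr).
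\]
The logarithm of $N^{d+1}$ is taken coordinatewise, so
\begin{equation}\label{eq:separated}
\ell\Bigl(\log\bigl(g_b(\mathbf 0)^{-1}\boldsymbol\beta_b(\bw)\bigr)\Bigr)
=\sum_{i=0}^dQ_i(w_i)
\qquad(\bw\in\R^{d+1}).
\end{equation}
By \eqref{eq:coset}, the left side vanishes when $w_i=x+p_i(\bt)$. Thus
$(Q_i)\in\cR(\bp)$, and \eqref{eq:separated} vanishes for every
$\bw\in V_{\bp}$. As $\ell$ was arbitrary,
$\log(g_b(\mathbf 0)^{-1}\boldsymbol\beta_b(\bw))\in\fh_{\bp}$ for such
$\bw$.

For (ii), let $\widetilde g_b$ and $\widetilde\Psi_{j,\bz}$ be the maps
associated with $\bp'$. Part (i) and $V_{\bp'}=V_{\bp}$ show that
$\widetilde g_b$ takes all its values in $g_b(\mathbf 0)H_{\bp}$. Its left
logarithmic derivatives $\widetilde\Psi_{j,\bz}(v_b)$ therefore lie in
$\fh_{\bp}$. This holds for every $b$, and $v_b$ ranges over $\fn$, so
$H_{\bp'}\subseteq H_{\bp}$. By symmetry the groups are equal, and hence
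$\widetilde g_b(\mathbf 0)H_{\bp'}=g_b(\mathbf 0)H_{\bp}$.

For (iii), Lemma~\ref{lem:diagonal} and (i) give
$\boldsymbol\beta_b(n,\ldots,n)\in g_b(\mathbf 0)H_{\bp}$ for all
$n\in\Z$. The case $n=0$ shows that this coset is $H_{\bp}$. The closed
set $H_{\bp}\Lambda^{d+1}/\Lambda^{d+1}$ then contains all points
$(F_b^n\Lambda,\ldots,F_b^n\Lambda)$, which are dense in the diagonal.
\end{proof}

\section{Recurrence and comparison of limits}\label{sec:recurrence}

\subsection{Necessity of the algebraic condition}\label{sec:necessity}

This direction uses Weyl systems in the standard way; compare
\cite{BLL07}. Fix an irrational $\alpha$ and $s\in\N$. The affine map
\begin{equation}\label{eq:weyl}
T(y_1,\ldots,y_s):=(y_1+\alpha,y_2+y_1,\ldots,y_s+y_{s-1})
\end{equation}
of $\T^s$ is totally minimal and totally ergodic, and
$T^n0=\bigl(\binom n1\alpha,\ldots,\binom ns\alpha\bigr)$. Expanding in
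the binomial basis, we see that each $Q\in\Z[u]$ of degree at most $s$
determines a continuous map $\chi_Q:\T^s\to\T$ with
$\chi_Q(T^n0)=Q(n)\alpha$.

Suppose that (Alg) fails. Clearing denominators gives $Q_i\in\Z[u]$ and
$a\in\N$ with
\begin{equation}\label{eq:integer}
\sum_{i=1}^d\bigl(Q_i(x+p_i(\bt))-Q_i(x)\bigr)=a.
\end{equation}
Take $s\geq\max_i\deg Q_i$. For each $\bn\in\Z^m$, the identity
\[
\sum_{i=1}^d\bigl(\chi_{Q_i}(T^{p_i(\bn)}y)-\chi_{Q_i}(y)\bigr)=a\alpha
\]
holds on the dense orbit of $0$, and hence everywhere. Let $U$ be a
nonempty open set whose image under each $\chi_{Q_i}$ has diameter less
than $\|a\alpha\|_{\T}/d$. Then
$\bigcap_{i=0}^dT^{-p_i(\bn)}U=\emptyset$ for all $\bn$. Thus (Meas) and
(Top) both fail.

\subsection{A uniform lower bound}

Positivity on a subnilmanifold containing the diagonal was proved in
\cite[Section~2]{BLL} by means of density points. We need a bound that
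does not depend on the nilmanifold.

\begin{lemma}\label{lem:uniform}
For $d,s\in\N$ and $0<\delta\leq1$ there is $c_0(d,s,\delta)>0$ with the
following property. Let $X=N/\Lambda$, with $N$ connected, simply
connected, and of step at most $s$. Let $H\leq N^{d+1}$ be connected and
rational, and suppose that $C:=H\Lambda^{d+1}/\Lambda^{d+1}$ contains the
diagonal. Then every continuous $f:X\to[0,1]$ with
$\int f\,dm_X\geq\delta$ satisfies
\[
\int_Cf\otimes\cdots\otimes f\,dm_C\geq c_0(d,s,\delta).
\]
\end{lemma}

\begin{proof}
Let $\mathsf G$ be the free nilpotent group of step $s$ on
$a_0,\ldots,a_d$. It acts on $\Omega:=[0,1]^{\mathsf G}$ by
$(a\omega)(g):=\omega(ga)$. The invariant probability measures $\mu$ with
$\int\omega(e)\,d\mu\geq\delta$ form a weakly compact set $\mathcal K$.
The functions
\[
I_R(\mu):=\sum_{n=1}^R\int\prod_{i=0}^d\omega(a_i^n)\,d\mu(\omega)
\]
are continuous on $\mathcal K$ and nondecreasing in $R$. By
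Theorem~\ref{thm:nilrec}, applied to $\{\omega:\omega(e)>0\}$, the open
sets $\{I_R>0\}$ cover $\mathcal K$. Hence there are $R$ and $c>0$,
depending only on $d,s,\delta$, with $I_R\geq c$ on $\mathcal K$.

Choose $h=(h_0,\ldots,h_d)\in H$ acting minimally on $C$. Such an element
exists by Corollary~\ref{cor:limit} with $A=\operatorname{id}$. Since $C$
is connected, every $h^n$, $n\in\N$, is uniquely ergodic on $C$. For
$r\in\N$, let $\mathsf G$ act on $X$ through $a_i\mapsto h_i^r$. The image
of $m_X$ under the equivariant map $y\mapsto(f(gy))_{g\in\mathsf G}$
belongs to $\mathcal K$, so
\[
\sum_{n=1}^R\int_X(f\otimes\cdots\otimes f)
\bigl(h^{nr}(y,\ldots,y)\bigr)\,dm_X(y)\geq c.
\]
Every $(y,\ldots,y)$ lies in $C$. Averaging over $r$, and using unique
ergodicity and dominated convergence, we obtain the lemma with $c_0=c/R$.
\end{proof}

\subsection{Proof of the dynamical results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
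By Section~\ref{sec:necessity}, each of (Meas) and (Top) implies (Alg).
Assume (Alg), and take $s$ from Theorem~\ref{thm:char}.

A totally ergodic nilsystem of step at most $s$ is conjugate to an affine
system $F_b$, with $b$ irrational and $N$ of step at most $s$. On such a
system, Corollary~\ref{cor:limit}, Proposition~\ref{prop:hull}(iii), and
Lemma~\ref{lem:uniform} give $L_{\bp}(f)\geq c:=c_0(d,s,\delta/2)$ for
every continuous $[0,1]$-valued $f$ of integral at least $\delta/2$. By
\eqref{eq:stability}, the bound extends to measurable $[0,1]$-valued $f$
of integral at least $\delta$.

Now let $(X,\mu,T)$ be totally ergodic and $\mu(E)\geq\delta$. The
nilsystems whose inverse limit is $\mathcal Z_s$ are totally ergodic. The
conditional expectations of $\mathbf 1_E$ on them converge in $L^1$ to
$\mathbb E(\mathbf 1_E\mid\mathcal Z_s)$. Theorem~\ref{thm:char} and
\eqref{eq:stability} yield $L_{\bp}(\mathbf 1_E)\geq c$, and in particular
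(Meas).

To prove (Top), we first reduce to one variable. Let $\rho$ be a common
denominator of the coefficients of $\bp$, take an integer
$M>\binom{d+1}2\max_i\deg p_i$, and put
\[
\mathbf r(t):=(\rho t,\rho t^M,\ldots,\rho t^{M^{m-1}}).
\]
The substitution $\bt=\mathbf r(t)$ is injective on polynomials in
$(x,\bt)$ of degree less than $M$ in $\bt$. Hence
$\bp\circ\mathbf r\in\Z[t]^d$ is a family. By Lemma~\ref{lem:degree}, a
solution of \eqref{eq:obstruction} for $\bp\circ\mathbf r$ would also be
one for $\bp$. Thus $\bp\circ\mathbf r$ satisfies (Alg), and therefore
(Meas).

Let $(X,T)$ be totally minimal, and let $U$ and $W$ be as in
Theorem~\ref{thm:qiu}. The open set $W$ contains the preimage of a
nonempty open subset $W'$ of a nilsystem factor of $X_\infty$. This factor
is totally minimal, hence totally ergodic, and $W'$ has positive Haar
measure. Applying (Meas) to $W'$ verifies the hypothesis of
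Theorem~\ref{thm:qiu} for $\bp\circ\mathbf r$. Its conclusion gives (Top)
with $\bn=\mathbf r(n')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
If $e^{2\pi i/k}$ is an eigenvalue, then the rotation on $\Z/k\Z$ is a
factor. Applying (i) to one of its fibers gives (ii).

Assume (ii), and let $\mu(E)>0$. There are $\varepsilon>0$ and
$B\in\mathcal Z_s$ of positive measure with
$\mathbb E(\mathbf 1_E\mid\mathcal Z_s)\geq\varepsilon\mathbf 1_B$. We use
an argument of Furstenberg and Katznelson, reproduced in
\cite[Lemma~2.1]{BLL}. By martingale convergence, some nilsystem factor
$\mathcal Y$ is such that
\[
B':=\Bigl\{\mathbb E(\mathbf 1_B\mid\mathcal Y)\geq1-\frac1{2(d+1)}\Bigr\}
\]
has positive measure. The conditional union bound gives
$\mu(\bigcap_{i=0}^dT^{-n_i}B)\geq\frac12\mu(\bigcap_{i=0}^dT^{-n_i}B')$
for all integers $n_i$. It therefore suffices to prove that
$L_{\bp}(\mathbf 1_{B'})>0$.

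Let $\kappa$ be the number of components of this nilsystem, and choose a
component $X_0$ meeting $B'$ in positive measure. Since $e^{2\pi i/\kappa}$
is an eigenvalue, there is $\bn_0$ with $\kappa\mid p_i(\bn_0)$ for all
$i$. With $\rho$ as above, the polynomials
\[
\widetilde p_i(\bt):=\kappa^{-1}p_i(\bn_0+\kappa\rho\bt)
\]
are integer-valued. They satisfy (Alg), because a solution $Q_i(u)$ for
$\widetilde{\bp}$ would give the solution $Q_i(u/\kappa)$ for $\bp$. Apply
Theorem~\ref{thm:main} to $\widetilde{\bp}$, the totally ergodic system
$(X_0,T^\kappa)$, and the set $B'\cap X_0$. The correlation sequence of
$B'$ then has positive average on $\bn_0+\kappa\rho\Z^m$, and hence on
$\Z^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Suppose that $\cR(\bp)=\cR(\bp')$. Theorem~\ref{thm:char}, with one $s$
for both families, and \eqref{eq:stability} reduce the equality of the
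limits to continuous functions on a minimal affine system. There it
follows from Corollary~\ref{cor:limit} and
Proposition~\ref{prop:hull}(ii).

Conversely, suppose that the limits agree. The space $\cR(\bp)$ is spanned
by relations with integer coefficients; let $(Q_i)$ be one. On the system
\eqref{eq:weyl}, put $f_j:=\exp(2\pi i\chi_{Q_j})$. By \eqref{eq:limit},
$L_{\bp}(f_0,\ldots,f_d)=1$, whereas
\[
L_{\bp'}(f_0,\ldots,f_d)=\UClim_{(x,\bn)}e^{2\pi i\alpha P(x,\bn)},
\qquad P(x,\bt):=\sum_{j=0}^dQ_j(x+p_j'(\bt)).
\]
The polynomial $P$ has rational coefficients. By Weyl's theorem, this
limit is $0$ unless $P$ is constant, and it equals $1$ only if $P=0$.
Thus $\cR(\bp)\subseteq\cR(\bp')$, and symmetry gives equality.
\end{proof}

\section{Prime fields}\label{sec:finite}

In this section $m=1$, and $\|\cdot\|_{U^{s+1}}$ denotes the Gowers norm
on $\F_q$. We use two known results.

First, by \cite[Proposition~2.2]{Pe}, there are $s\in\N$ and $K,\theta>0$,
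depending on $\bp$, such that
\begin{equation}\label{eq:control}
|L_{\bp,q}(f_0,\ldots,f_d)|
\leq K\Bigl(\min_i\|f_i\|_{U^{s+1}}^\theta+q^{-\theta}\Bigr)
\end{equation}
whenever $|f_i|\leq1$. The statement there concerns integer polynomials
without constant term. One reduces to it by translating the $f_i$ and
replacing $t$ by $\rho t$.

Second, we use the periodic regularity lemma of Candela and Sisask
\cite[Theorem~3.4]{CS}, which rests on work of Szegedy, in the following
weak form. Given $s$ and $\varepsilon>0$, every $f:\F_q\to[0,1]$ is within
$\varepsilon$ in the $U^{s+1}$ norm of a $[0,1]$-valued function
$n\mapsto\phi(g(n)\Gamma)$. Here $(G/\Gamma,G_\bullet)$ belongs to a
finite list of filtered nilmanifolds, with $G$ connected and simply
connected, and $g\in\operatorname{poly}(\Z,G_\bullet)$ satisfies
$g(n+q)\Gamma=g(n)\Gamma$ for all $n$. The list and a bound for the
Lipschitz norm of $\phi$ depend only on $s$ and $\varepsilon$.

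\subsection{Periodic affine models}

Let $q_k\to\infty$ be primes. A \emph{periodic model} for $(q_k)$ is an
affine datum together with a convergent sequence $b_k\to b$ such that
$F_{b_k}^{q_k}(\Lambda)=\Lambda$. Each $\varphi\in C(N/\Lambda)$ then
defines a function $\varphi^{(k)}(n):=\varphi(F_{b_k}^n\Lambda)$ on
$\F_{q_k}$. The model is \emph{generic} if $(b_k)$ is generic. For a
periodic sequence, the uniform Ces\`aro limit is the average over a
period. For a generic model, Proposition~\ref{prop:equi} and its case
$d=0$ therefore give
\begin{equation}\label{eq:finite-limit}
\begin{gathered}
L_{\bp,q_k}(\varphi_0^{(k)},\ldots,\varphi_d^{(k)})
\longrightarrow\int\varphi_0\otimes\cdots\otimes\varphi_d\,d\lambda_{\bp,b},\\
\frac1{q_k}\sum_{n\in\F_{q_k}}\varphi^{(k)}(n)
\longrightarrow\int\varphi\,dm_{N/\Lambda}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:model}
Let $f_{i,k}:\F_{q_k}\to[0,1]$, where $i$ runs over a finite set, and let
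$s\in\N$ and $\varepsilon>0$. After passing to a subsequence, there are a
generic periodic model and continuous $\varphi_i:N/\Lambda\to[0,1]$ with
\begin{equation}\label{eq:approx}
\limsup_{k\to\infty}\|f_{i,k}-\varphi_i^{(k)}\|_{U^{s+1}}\leq\varepsilon
\qquad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction of a model.}
Apply the regularity lemma to each $f_{i,k}$ and take the product of the
nilmanifolds over $i$. Pass to a subsequence, using the Arzel\`a--Ascoli
theorem. We obtain a fixed $(G/\Gamma,G_\bullet)$, fixed continuous
functions $\phi_i$, and $q_k$-periodic orbits $g_k(n)\Gamma$, such that
\eqref{eq:approx} holds with $\phi_i(g_k(\cdot)\Gamma)$ in place of
$\varphi_i^{(k)}$. Truncating the real part, we may take $\phi_i$ to be
$[0,1]$-valued.

We linearize these orbits in the usual way; see \cite[Chapter~14]{HKb}.
The group $N:=\operatorname{poly}(\Z,G_\bullet)$ is a connected, simply
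connected nilpotent Lie group, and its $\Gamma$-valued elements form a
lattice $\Lambda$. The shift $(Ay)(n):=y(n+1)$ preserves $\Lambda$. It is
unipotent, because $A_*-\operatorname{id}$ lowers the degree of a
$\operatorname{Lie}(G)$-valued polynomial.

Write $g_k=y_k\gamma_k$ with $\gamma_k\in\Lambda$ and $y_k$ bounded, and
pass to a subsequence on which $y_k\to y_\infty$. Put
$b_k:=y_k^{-1}A(y_k)$. Then $F_{b_k}^n(\Lambda)=y_k^{-1}A^n(y_k)\Lambda$,
which equals $\Lambda$ for $n=q_k$. Set
$\varphi_i(y\Lambda):=\phi_i(y_\infty(0)y(0)\Gamma)$. Uniformly in $n$,
\[
\varphi_i^{(k)}(n)=\phi_i\bigl(y_\infty(0)y_k(0)^{-1}g_k(n)\Gamma\bigr)
=\phi_i(g_k(n)\Gamma)+o(1).
\]
This gives a periodic model satisfying \eqref{eq:approx}.

\emph{Reduction to a generic model.}
Suppose that the model is not generic. Along a subsequence, some
$\eta\in\Xi$ takes integer values at the $b_k$. Rescale $\eta$ so that
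$\eta(\Lambda)=\Z$; the numbers $\eta(b_k)$ then have a fixed common
denominator. Periodicity and Lemma~\ref{lem:interpolation} give
$q_k\eta(b_k)\in\Z$. As the primes $q_k$ tend to infinity, $\eta(b_k)$ is
eventually an integer. Since it converges, it eventually equals
$\eta(\gamma)$ for a fixed $\gamma\in\Lambda$. Put
\[
N':=\ker\eta,\qquad\Lambda':=\Lambda\cap N',\qquad
A'(y):=\gamma A(y)\gamma^{-1},\qquad b_k':=b_k\gamma^{-1}\in N'.
\]
The automorphism $A'$ preserves $N'$ and $\Lambda'$. It is unipotent,
being conjugation by $\gamma\tau$ in the nilpotent group $\widehat N$. The
embedding $N'/\Lambda'\to N/\Lambda$ intertwines the affine maps
associated with $b_k'$ and $b_k$. Restricting the $\varphi_i$, we obtain a
periodic model of smaller dimension with the same functions
$\varphi_i^{(k)}$. After finitely many such steps the model is generic.
\end{proof}

In the other direction, periodic orbits are available for every prime.
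The next lemma plays the role of the construction of periodic
nilsequences in \cite{CS}.

\begin{lemma}\label{lem:periodic}
For every affine datum and every $b\in N$, there are $b_q\in N$ such that
$F_{b_q}^q(\Lambda)=\Lambda$ and $b_q\to b$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Engel's theorem over $\Q$ gives connected rational subgroups
$N=N^{(0)}\supset\cdots\supset N^{(r)}=\{e\}$, normal in $\widehat N$,
such that $N^{(j)}/N^{(j+1)}$ is one-dimensional and central in
$\widehat N/N^{(j+1)}$. Choose
$\gamma_j\in(\Lambda\cap N^{(j)})\setminus N^{(j+1)}$.

Suppose that $y\in N$ satisfies $\beta_y(q)\in N^{(j)}\Lambda$. Then
$\beta_y(q)\in N^{(j+1)}\gamma_j^a\Lambda$ for some $a\in\R$. Choose
$\xi_j\in[0,1/q]$ with $a+q\xi_j\in\Z$, and put $y':=\gamma_j^{\xi_j}y$.
Since $\beta_y(q)=(y\tau)^q\tau^{-q}$, centrality gives
\[
\beta_{y'}(q)\in N^{(j+1)}\gamma_j^{q\xi_j}\beta_y(q)
\subseteq N^{(j+1)}\Lambda.
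\]
Starting from $y=b$ and $j=0$, we arrive at
$b_q=\gamma_{r-1}^{\xi_{r-1}}\cdots\gamma_0^{\xi_0}b$ with
$\beta_{b_q}(q)\in\Lambda$ and $0\leq\xi_j\leq1/q$.
\end{proof}

\subsection{Proof of the finite field results}

\begin{lemma}\label{lem:rounding}
Let $f$ be a $[0,1]$-valued function with mean at least
$\delta-\varepsilon$. If it is defined on a totally ergodic system, then
$L_{\bp}(f)\geq\sigma(\delta)-(d+1)\varepsilon$. If it is defined on
$\F_q$, then
$L_{\bp,q}(f)\geq\sigma_q(\delta)-(d+1)\varepsilon-O_{\bp}(q^{-1/2})$.
\end{lemma}

\begin{proof}
The product of a totally ergodic system with the Bernoulli shift on
$[0,1]^{\Z}$ is totally ergodic. In this product, the set
$E:=\{(y,\omega):\omega_0\leq f(y)\}$ has measure $\int f$. It satisfies
$L_{\bp}(\mathbf 1_E)=L_{\bp}(f)$, because the $p_i(n)$ are distinct for
all but finitely many $n$. Enlarge $E$ to measure $\delta$ if necessary,
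and apply \eqref{eq:stability}.

In $\F_q$, the same enlargement shows that every set $E$ satisfies
\[
L_{\bp,q}(\mathbf 1_E)\geq\sigma_q(\delta)
-(d+1)\bigl(\max\{0,\delta-|E|/q\}+1/q\bigr).
\]
Let $E$ contain each $x$ independently with probability $f(x)$, and take
expectations. The left side has expectation
$L_{\bp,q}(f)+O_{\bp}(1/q)$, and the variance of $|E|/q$ is at most $1/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $s,K,\theta$ from \eqref{eq:control}. For the model supplied by
Lemma~\ref{lem:model}, telescoping with \eqref{eq:control} and using
\eqref{eq:finite-limit} gives
\begin{equation}\label{eq:transfer}
\limsup_{k\to\infty}\Bigl|L_{\bp,q_k}(f_{0,k},\ldots,f_{d,k})
-\int\varphi_0\otimes\cdots\otimes\varphi_d\,d\lambda_{\bp,b}\Bigr|
\leq(d+1)K\varepsilon^\theta.
\end{equation}

(i) Choose primes $q_k$ along which $\sigma_q(\delta)$ tends to its lower
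limit, and extremal sets $E_k$. Apply Lemma~\ref{lem:model} to the single
sequence $\mathbf 1_{E_k}$. The resulting function $\varphi$ has integral
at least $\delta-\varepsilon$, because a Gowers norm dominates the
absolute value of the mean. For every irrational $b'$,
Corollary~\ref{cor:limit} and Lemma~\ref{lem:rounding} give
\[
\int\varphi\otimes\cdots\otimes\varphi\,d\lambda_{\bp,b'}
\geq\sigma(\delta)-(d+1)\varepsilon.
\]
By density and continuity, this also holds for $b'=b$. Combining it with
\eqref{eq:transfer} and letting $\varepsilon\to0$, we get
$\liminf_q\sigma_q(\delta)\geq\sigma(\delta)$.

For the reverse inequality, Theorem~\ref{thm:char} and
\eqref{eq:stability} provide a minimal affine system $F_b$ and a
continuous $[0,1]$-valued $\varphi$ with
$\int\varphi\geq\delta-\varepsilon$ and
$L_{\bp}(\varphi)\leq\sigma(\delta)+\varepsilon$.
Lemma~\ref{lem:periodic} gives a periodic model for the sequence of all
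large primes. It is generic because $b$ is irrational. By
\eqref{eq:finite-limit}, \eqref{eq:limit}, and Lemma~\ref{lem:rounding},
$\limsup_q\sigma_q(\delta)\leq\sigma(\delta)+(d+2)\varepsilon$.

(ii) Under (Alg), Theorem~\ref{thm:main} gives $\sigma(\delta)>0$, so the
first assertion follows from (i). Otherwise take an identity
\eqref{eq:integer} and a large prime $q$. Choose an integer $\xi$ with
$\xi a\equiv(q-1)/2\pmod q$. Divide $\T$ into $4d$ equal arcs, and color
$x\in\F_q$ by the list of arcs containing the points $\xi Q_i(x)/q$,
$1\leq i\leq d$. By \eqref{eq:integer}, a monochromatic progression would
force $\|\xi a/q\|_{\T}\leq1/4$. But $\|\xi a/q\|_{\T}\geq1/3$.

(iii) Suppose that the two forms differ by at least a fixed positive
amount on tuples $(f_{i,k})_i$ over primes $q_k\to\infty$. Choose
$s,K,\theta$ valid for both families, and apply Lemma~\ref{lem:model}.
Then \eqref{eq:transfer} holds for $\bp$ and for $\bp'$, and the two
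integrals are equal by Proposition~\ref{prop:hull}(ii). This is a
contradiction for small $\varepsilon$.
\end{proof}

\appendix

\section{A model family}\label{sec:model}

We apply the criterion to an arithmetic progression with one additional
term. These polynomials have no common complex zero, and for $k\geq2$ they
are linearly dependent.

\begin{proposition}
Let $k\in\N$, and let $r\in\Z[t]$ satisfy $r(0)\neq0$. Then
$(t,2t,\ldots,kt,r(t))$ satisfies \textup{(Alg)} if and only if
$\deg r>k$. If $\deg r=k\geq2$, every solution of \eqref{eq:obstruction}
contains a polynomial of degree at least $k$.
\end{proposition}

\begin{proof}
For $1\leq l\leq k$, the $l$th finite difference of $u^l$ gives
\[
l!\,t^l=\sum_{j=1}^l(-1)^{l-j}\binom lj\bigl((x+jt)^l-x^l\bigr).
\]
If $\deg r\leq k$, subtracting multiples of these expressions from
$(x+r(t))-x$ leaves the nonzero constant $r(0)$. Hence (Alg) fails.

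Now suppose that $\deg r\geq2$ and that $Q_1,\ldots,Q_{k+1}$ solve
\eqref{eq:obstruction}. Setting $t=0$ shows that $Q_{k+1}$ is nonconstant.
The top homogeneous part of $Q_{k+1}(x+r(t))-Q_{k+1}(x)$ is then a nonzero
multiple of $t^l$, where $l=\deg r\cdot\deg Q_{k+1}\geq\deg r$. Some $Q_j$
with $j\leq k$ must have degree at least $l$ to cancel it, which proves
the last assertion. The homogeneous operator
$\prod_{j=0}^k(\partial_t-j\partial_x)$ annihilates all the other terms of
\eqref{eq:obstruction}, and therefore annihilates $t^l$. Thus $l\leq k$,
and no solution exists when $\deg r>k$.
\end{proof}

For example, every dense subset of a large prime field contains
$x,x+t,x+2t,x+3t,x+t^4+1$, whereas some sets of density bounded away from
zero avoid $x,x+t,x+2t,x+3t,x+t^3+1$.

\begin{thebibliography}{99}

\bibitem{BL} V.~Bergelson and A.~Leibman, \emph{Polynomial extensions of
van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc.
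\textbf{9} (1996).

\bibitem{BLL07} V.~Bergelson, A.~Leibman, and E.~Lesigne,
\emph{Complexities of finite families of polynomials, Weyl systems, and
constructions in combinatorial number theory}, J. Anal. Math.
\textbf{103} (2007).

\bibitem{BLL} V.~Bergelson, A.~Leibman, and E.~Lesigne, \emph{Intersective
polynomials and the polynomial Szemer\'edi theorem}, Adv. Math.
\textbf{219} (2008); arXiv:0710.4862.

\bibitem{BC} J.~Bourgain and M.-C.~Chang, \emph{Nonlinear Roth type
theorems in finite fields}, Israel J. Math. \textbf{221} (2017).

\bibitem{CS} P.~Candela and O.~Sisask, \emph{Convergence results for
systems of linear forms on cyclic groups, and periodic nilsequences},
SIAM J. Discrete Math. \textbf{28} (2014); arXiv:1212.3681.

\bibitem{CG} L.~Corwin and F.~Greenleaf, \emph{Representations of
nilpotent Lie groups and their applications, Part I}, Cambridge University
Press, 1990.

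\bibitem{Cr} E.~Croot, \emph{The minimal number of three-term arithmetic
progressions modulo a prime converges to a limit}, Canad. Math. Bull.
\textbf{51} (2008).

\bibitem{Fr} N.~Frantzikinakis, \emph{Multiple ergodic averages for three
polynomials and applications}, Trans. Amer. Math. Soc. \textbf{360}
(2008).

\bibitem{FK} N.~Frantzikinakis and B.~Kra, \emph{Polynomial averages
converge to the product of integrals}, Israel J. Math. \textbf{148}
(2005).

\bibitem{Fu} H.~Furstenberg, \emph{Ergodic behavior of diagonal measures
and a theorem of Szemer\'edi on arithmetic progressions}, J. Anal. Math.
\textbf{31} (1977).

\bibitem{G+} D.~Glasscock, A.~Koutsogiannis, A.~N.~Le, J.~Moreira,
F.~K.~Richter, and D.~Robertson, \emph{A structure theorem for polynomial
return-time sets in minimal systems}, arXiv:2511.02080.

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of
polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012);
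erratum, \textbf{179} (2014).

\bibitem{HK} B.~Host and B.~Kra, \emph{Nonconventional ergodic averages
and nilmanifolds}, Ann. of Math. \textbf{161} (2005).

\bibitem{HKp} B.~Host and B.~Kra, \emph{Convergence of polynomial ergodic
averages}, Israel J. Math. \textbf{149} (2005).

\bibitem{HKb} B.~Host and B.~Kra, \emph{Nilpotent structures in ergodic
theory}, American Mathematical Society, 2018.

\bibitem{Ku} B.~Kuca, \emph{On several notions of complexity of polynomial
progressions}, Ergodic Theory Dynam. Systems \textbf{43} (2023);
arXiv:2104.07339.

\bibitem{L98} A.~Leibman, \emph{Multiple recurrence theorem for measure
preserving actions of a nilpotent group}, Geom. Funct. Anal. \textbf{8}
(1998).

\bibitem{L05a} A.~Leibman, \emph{Convergence of multiple ergodic averages
along polynomials of several variables}, Israel J. Math. \textbf{146}
(2005).

\bibitem{L05b} A.~Leibman, \emph{Pointwise convergence of ergodic averages
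for polynomial actions of $\Z^d$ by translations on a nilmanifold},
Ergodic Theory Dynam. Systems \textbf{25} (2005).

\bibitem{L10} A.~Leibman, \emph{Orbit of the diagonal in the power of a
nilmanifold}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{OQY} K.~Ouyang, J.~Qiu, and X.~Ye, \emph{Connectedness of
polynomial diagonal orbit closures for minimal nilrotations and
applications}, arXiv:2608.22508.

\bibitem{Pa} W.~Parry, \emph{Ergodic properties of affine transformations
and flows on nilmanifolds}, Amer. J. Math. \textbf{91} (1969).

\bibitem{Pe} S.~Peluse, \emph{On the polynomial Szemer\'edi theorem in
finite fields}, Duke Math. J. \textbf{168} (2019).

\bibitem{Qiu} J.~Qiu, \emph{Polynomial orbits in totally minimal systems},
Adv. Math. \textbf{432} (2023).

\end{thebibliography}

\end{document}
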